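\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\def\E{\operatorname{\mathbb{E}}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\Ent{\operatorname{Ent}}
\def\diag{\operatorname{diag}}
\def\rk{\operatorname{rk}}
\def\negl{\mathrm{negl}}
\def\one{\mathbf{1}}
\def\ee{\mathrm{e}}
\def\Zh{\widehat Z}
\def\norm#1{\lVert#1\rVert}
\let\eps=\varepsilon

\begin{document}
\title{Asymptotic enumeration of perfect matchings\\ in symmetric hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Latin hypercubes, orthogonal arrays, subspace designs, large sets and
resolvable designs are all perfect matchings in symmetric hypergraphs.
They are counted by complex integrals that do not concentrate near
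their saddle points. We prove that the saddle-point expansion is
nevertheless correct to all orders. The theorem holds for every regular
edge-transitive hypergraph that satisfies a codegree condition and two
linear-algebraic conditions, and for which divisibility permits a
perfect matching. The proof uses no absorbers and no earlier existence
theorem.

As applications we obtain formulas with relative error $o(1)$ for all
of the objects above. In particular, we determine the asymptotic number
of Latin hypercubes of each fixed dimension.
\end{abstract}

\section{Introduction}\label{S:intro}

Many problems of design theory ask for a collection of blocks that
meets each of a list of requirements exactly once. Taking the
requirements as vertices and the blocks as edges, we obtain a hypergraph
$H=(V,E)$ whose perfect matchings are the solutions. With $N=|V|$,
their number is
\begin{equation}\label{cauchy}
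 \frac1{(2\pi i)^N}\oint\!\cdots\!\oint
 \frac{\exp\bigl(\sum_{e\in E}\prod_{v\in e}x_v\bigr)}
      {\prod_{v\in V}x_v^{2}}\,\prod_{v\in V}dx_v .
\end{equation}
For example, if the edges are the cells of $[n]^{t+1}$ and the vertices
are the axis-parallel lines, then \eqref{cauchy} counts Latin hypercubes
of dimension~$t$. If the edges are the $k$-dimensional subspaces of
$\mathbb F_q^n$ and the vertices are the $t$-dimensional subspaces, it
counts $q$-analogues of Steiner systems.

When each requirement has to be met a large number $\lambda$ of times,
such integrals yield to the saddle-point method; see McKay and
Wormald~\cite{MW} and Barvinok and Hartigan~\cite{BH}. Isaev and
McKay~\cite{IM} gave a general treatment of the main step, which is to
estimate $\E\ee^{f(Y)}$ for a complex function $f$ of a truncated
gaussian vector~$Y$. Cumulants give further terms~\cite{IMZ}. The result
closest to ours is that of Kuperberg, Lovett and Peled~\cite{KLP}, who
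count the solutions of any symmetric problem whose linear relations are
spanned by short ones. They need the number of blocks to exceed a large
power of the number of independent constraints, which excludes
$\lambda=1$.

For $\lambda=1$ there is exponentially large cancellation in
\eqref{cauchy}, and the known estimates are much less precise. If $H$ is
$r$-uniform and $D$-regular, they typically take the form
$((1+o(1))D/\ee^{r-1})^{N/r}$. For Latin hypercubes the upper bound is
due to Linial and Luria~\cite{LL}. Lower bounds were proved by Keevash
for designs~\cite{Kcount} and their partite relatives~\cite{KII}, and by
Keevash, Sah and Sawhney~\cite{KSS} for subspace designs. Relative error
$o(1)$ has been achieved for some special structures, notably Latin
rectangles with few rows~\cite{GM,LLW} and transversals of group tables
and quasirandom Latin squares~\cite{EMM1,EMM2}.

We will show, under general conditions, that the expansion for large
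$\lambda$ remains valid down to $\lambda=1$. As one consequence, the
number of Latin hypercubes of order $n$ and fixed dimension $t$ is
\[
 \Bigl(\frac n{\ee^t}\Bigr)^{n^t}(2\pi)^{((t+1)n^t-\rho)/2}\,
 n^{(\rho-(t+1)(n-1)^t)/2}\exp\bigl(\mathcal P(n)+O(1/n)\bigr),
\]
where $\rho=n^{t+1}-(n-1)^{t+1}$ and $\mathcal P$ is a computable
polynomial of degree less than~$t$.

We estimate the integral directly only for very large $\lambda$. The
rest of the proof shows that the ratio $h$ of the true count to the
predicted count barely changes when one edge is added to the
requirements. It has three parts.
\begin{itemize}\itemsep=0pt
\item[(a)] Entropy and symmetry show that $h$ is roughly constant near
 the vertex set of a small random matching.
\item[(b)] Splitting a matching into many small random pieces turns (a)
 into very strong bounds on high-order differences of~$h$. A linear
 recurrence transfers these bounds to the first differences.
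\item[(c)] A logarithmic Sobolev inequality shows that, for all but a
 negligible number of perfect matchings, the small pieces behave as
 in~(a).
\end{itemize}
Comparing a count with an approximate solution of its recurrences is an
idea of Liebenau and Wormald~\cite{LW}, though our recurrence and our
uniqueness argument differ from theirs. Kwan~\cite{Kwan} compared part
of a random design with a random greedy process.

\subsection{Summary of the paper}

Section~\ref{S:main} defines the expansion and states the main theorem.
Section~\ref{S:approx} shows that the expansion nearly satisfies the
same recurrence as the true count. Section~\ref{S:greedy} introduces a
random greedy matching and proves entropy inequalities for it.
Parts (a) and (b) occupy Section~\ref{S:smooth}, and
Section~\ref{S:proof} carries out (c) and completes the proof.
The applications are in Section~\ref{S:examples}. Three technical lemmas
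are postponed to the Appendix.

\section{The number of perfect matchings}\label{S:main}

Let $H=(V,E)$ be an $r$-uniform $D$-regular hypergraph on $N$ vertices,
with $r\ge2$. We identify edges and vertices with their indicator
vectors, and write $x^d=\prod_vx_v^{d_v}$, $d!=\prod_vd_v!$ and
$|d|=\sum_vd_v$. Let $\Lambda$ and $\Sigma$ be the integer span and the
real span of~$E$. Let $\rho=\dim\Sigma$, let $\det\Lambda$ be the
covolume of $\Lambda$ in $\Sigma$, and let $\Pi$ be the orthogonal
projection onto $\Sigma^\perp$. Define
\[
 Q=I+A=D^{-1}\sum_{e\in E}ee^{\mathrm T},
\]
and let $Q^+$ be its Moore--Penrose inverse. Matrix norms are the induced
norms. A \textit{trade} is a vector $z\in\mathbb Z^E$ with
$\sum_ez_ee=0$, and its \textit{size} is $\norm z_1$.

For a nonnegative integer vector $d$, let $H(d)$ be obtained from $H$ by
replacing each vertex $v$ by $d_v$ copies and each edge $e$ by its $d^e$
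copies. Let $Z(d)$ be the number of perfect matchings of $H(d)$, so that
$Z(\one)$ equals~\eqref{cauchy}. With $\Psi(x)=\sum_ex^e$, we have
$Z(d)=d!\,[x^d]\ee^{\Psi}$ and
\begin{equation}\label{rec}
 Z(d)=\sum_{e\ni v}d^{e-v}Z(d-e)\qquad\text{whenever }d_v\ge1.
\end{equation}

\subsection{The saddle-point series}

Let $d$ lie in the relative interior of the cone generated by~$E$.
There is a positive vector $w$ with $\sum_{e\ni v}d^{e-v}w^e=1$ for
all~$v$, and the numbers $m_e=d^ew^e$ are uniquely determined. Let
$\Omega$ be the restriction of $\sum_em_eee^{\mathrm T}$ to $\Sigma$, let
$Y$ be a centred gaussian vector in $\Sigma$ with covariance
$\Omega^{-1}$, and put
$f(y)=\sum_em_e\sum_{l\ge3}(i\,y\cdot e)^l/l!$. Define
\begin{align*}
 F_0(d)&=\sum_em_e-\sum_vd_v(1+\log w_v),\\
 F_1(d)&=\log\det\Lambda+\tfrac12\sum_v\log(2\pi d_v)
        -\tfrac12\log\det(2\pi\Omega).
\end{align*}
For $j\ge2$, let $F_j(d)$ be the part homogeneous of degree $1-j$ in $d$
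of the formal series
\begin{equation}\label{cumulants}
 \sum_{l\ge1}\frac{\mathrm{cum}_l(f(Y))}{l!}
 +\sum_v\Bigl(\frac1{12d_v}-\frac1{360d_v^3}+\cdots\Bigr).
\end{equation}
Here $\mathrm{cum}_l$ is the $l$-th cumulant, and the second series is
Stirling's. Each $F_j$ is a finite sum. Note that
\[
 \ee^{F_0(\lambda\one)+F_1(\lambda\one)}
 =\bigl(D(\lambda/\ee)^{r-1}\bigr)^{\lambda N/r}\,
  \frac{(2\pi\lambda)^{(N-\rho)/2}\det\Lambda}{\sqrt{\det(Q|_\Sigma)}} .
\]

If $H$ is fixed and $d\in\Lambda$ tends to infinity inside a closed
subcone of the interior, Laplace's method shows that $\sum_jF_j(d)$ is
an asymptotic expansion of $\log Z(d)$. Substituting it into \eqref{rec}
along rational rays, and using continuity, gives an identity of formal
power series in~$s$:
\begin{equation}\label{formal}
 \sum_{e\ni v}d^{e-v}
 \exp\Bigl(\sum_{j\ge0}s^{j-1}\bigl(F_j(d-se)-F_j(d)\bigr)\Bigr)=1.
\end{equation}

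\subsection{The main theorem}

\begin{thm}\label{main}
Fix $r\ge2$, $J\ge1$ and $c,C_0>0$. Let $H$ be an $r$-uniform
$D$-regular hypergraph on $N$ vertices with the following properties.
\begin{itemize}\itemsep=0pt
\item[(H1)] The automorphism group of $H$ is transitive on the edges.
\item[(H2)] For every vertex $v$ and matching $M$, at most $N^{-c}D$ of
 the edges containing $v$ share two or more vertices with an edge
 of~$M$.
\item[(H3)] $\norm{Q^+}_\infty\le C_0$.
\item[(H4)] For every $\omega\in\mathbb R^E$ there is
 $\xi\in\mathbb R^V$ with
 $\max_e|\omega_e-\xi\cdot e|\le N^{C_0}\max_z|\omega\cdot z|$, where
 $z$ ranges over the trades of size at most~$C_0$.
\end{itemize}
If $N$ is sufficiently large and $\lambda$ is a positive integer with
$\lambda\one\in\Lambda$, then
\[
 Z(\lambda\one)=\exp\Bigl(\,\sum_{j=0}^JF_j(\lambda\one)
   +O\bigl(N^{1-(J+1)c/(8r)}\bigr)\Bigr)
\]
uniformly in $H$ and $\lambda$. Moreover,
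$F_j(\lambda\one)=O(N^{1-jc/(8r)})$ for each fixed $j\ge2$.
\end{thm}

In particular, a large $H$ of this kind has a perfect matching if and
only if $\one\in\Lambda$, and finitely many terms give the number of
perfect matchings with relative error $o(1)$. Condition (H2) implies
that all codegrees are at most $N^{-c}D$, and it holds for every linear
hypergraph with $D\ge N^c$. Conditions (H1) and (H4) are counterparts of
the symmetry and bounded-basis conditions of~\cite{KLP}.

We use the following conventions. Choose $c_1>0$ sufficiently small in
terms of $r$ and $c$, then $b>0$ sufficiently small in terms of $r$
and $c_1$, and set
\[
 \kappa=N^{-c},\quad\beta=\kappa^{1/4},\quad\eps=N^{-c/(8r)},\quad
 \theta=N^{-b},\quad\sigma=\theta^{10},\quad\Delta_\mu=D\mu^{r-1}.
\]
Put $\Zh=\exp(F_0+\cdots+F_J)$ and $h=Z/\Zh$. From now on, write
$\lambda_0$ for the integer $\lambda$ of the theorem. Fix $a_0>0$ and put
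$C_1=5a_0+10r+20$. Given the bound on $F_j$, it is enough to prove that
$h(\lambda_0\one)=1+O(N^{-a_0})$ for sufficiently large~$J$. By
Lemma~\ref{classical}, we may assume that $\lambda_0\le N^{C_1}$.

A quantity is \textit{negligible}, written $\negl$, if for every fixed
$a$ it is $O(N^{-a})$ once $J$ is large enough. An event holds
\textit{with overwhelming probability} (w.o.p.) if it fails with
negligible probability. The symbol $\ell$ stands for $(\log N)^{O(1)}$.
The \textit{distance} between nonnegative vectors in $\Lambda$ is the
least number of steps $\pm e$ that lead from one to the other through
nonnegative vectors. In arithmetic expressions, a set of vertices or a
matching of $H(d)$ stands for its vector of vertex multiplicities.

We will twice use the following consequence of greedy edge colouring:
if $y$ is a fractional matching of an $r$-uniform hypergraph, then $y/r$
is a convex combination of matchings.

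\section{An approximate solution of the recurrence}\label{S:approx}

We need $\Zh$ at random vectors, which may have many zero entries. For
$x\in\mathbb R^V$, define symmetric matrices
\[
 \Phi_1(x)=\diag\Bigl(\frac1D\sum_{e\ni v}x^{e-v}\Bigr),\quad
 \Phi_2(x)_{uv}=\frac1D\sum_{e\ni u,v}x^{e-u-v},\quad
 \Phi_3(x)=A\diag(x)A,
\]
where $\Phi_2$ has zero diagonal. Let $\log N\le L\le N^{c_1}$ and
$\mu\ge1/L$. A nonnegative vector $d\in\Sigma$ is
\textit{$(\mu,L)$-typical} if $\norm d_\infty\le L\mu$ and
$\norm{\Phi_i(d/\mu)-\Phi_i(\one)}_2\le\beta$ for $i=1,2,3$. For such
$d$, let $\mathcal D(d)$ be the convex set of all vectors
$y=d+\delta+\delta'$, with $\delta,\delta'$ in the complexification
of~$\Sigma$, such that
\[
 \norm\delta_\infty<4L\mu,\qquad
 \max_v\sum_uA_{vu}|\delta_u|<\mu L^{-r},\qquad
 \norm{\delta'}_1<1/\eps .
\]

\begin{lemma}\label{ansatz}
Let $d$ be $(\mu,L)$-typical. Then $F_0,\ldots,F_J$ extend
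holomorphically to $\mathcal D(d)$ and its translates by edges, and the
following hold for $y\in\mathcal D(d)$.
\begin{itemize}\itemsep=0pt
\item[(a)] $\sum_{e\ni v}y^{e-v}\Zh(y-e)/\Zh(y)=1+O(\eps^J)$ for
 every~$v$.
\item[(b)] For $z\in\Sigma$, we have
 $\partial_z\log\Zh(y)=\frac{|z|}r\log\Delta_\mu+o(\norm z_1)$. If
 $\delta=0$, the error is $O(\eps\norm z_1)$.
\item[(c)] For $\xi\in\Sigma$, we have $\norm\xi_\infty=O(1)\max_v
 \bigl|\sum_{e\ni v}d^{e-v}(\xi\cdot e)\Zh(d-e)/\Zh(d)\bigr|$.
\item[(d)] $F_j(d)=O(|d|(\eps^2/\mu)^j)$ for $j\ge2$. If
 $\mu\le N^{O(1)}$, then $|\log\Zh(d)|\le N^{O(1)}$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $x=y/\mu$ and $w_v=\Delta_\mu^{-1/r}\ee^{\xi_v}$, and consider the
system
\begin{equation}\label{gauge}
 D^{-1}\sum_{e\ni v}x^{e-v}\ee^{\xi\cdot e}+(\Pi\xi)_v=1\qquad(v\in V).
\end{equation}
At $y=d$ and $\xi=0$, its Jacobian in $\xi$ is
$T=\Phi_1(x)+\Phi_2(x)\diag(x)+\Pi$. We first bound $T^{-1}$.

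Let $T_0=Q+\Pi$. By (H3), the matrices $\Pi=I-QQ^+$ and
$T_0^{-1}=Q^++\Pi$ have bounded $\infty$-norm, and hence bounded
$2$-norm. Write $T=T_0(I+K)$. The row sums of $\Phi_2(x)\diag(x)$ are
$r-1+O(\beta)$, so $\norm K_\infty=O(1)$. With $g=\diag(x-\one)$, we
have $K=T_0^{-1}Ag+O(\beta L)$ in the $2$-norm. Since $A$ commutes
with~$T_0$,
\[
 K^2=T_0^{-1}(AgA)T_0^{-1}g+O(\beta L^2)=O(\beta L^2)
\]
in the same norm. Thus
$\norm{K^{2i}}_\infty\le N^{1/2}\norm{K^2}_2^i=o(1)$ for
$i=\lceil5/c\rceil$, and the Neumann series gives
$\norm{T^{-1}}_\infty=O(1)$.

Now enlarge $\mathcal D(d)$ by allowing $\norm{\delta'}_1<R$, where
$R=\mu/\eps^2\gg1/\eps$. Moving from $d$ to $y$ changes the
coefficients $x^{e-v}/D$ in each equation by a total of $o(1)$ in
absolute value. By the codegree bound, the total is $O(\beta)$ if
$\delta=0$. The contraction principle gives a holomorphic solution
$\xi(y)$ of \eqref{gauge}, with $\norm\xi_\infty=o(1)$ or $O(\beta)$
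respectively. The Jacobian $T(y)$ at this solution has
$\norm{T(y)^{-1}}_\infty=O(1)$. If $y$ is real and positive, multiply
\eqref{gauge} by $x_v(\Pi\xi)_v$ and sum over $v$ to obtain $\Pi\xi=0$.
So $w$ is a saddle point and $\partial_zF_0=-z\cdot\log w$.

Take gradients within $\Sigma$, and give $\partial_e^lF_i$ the weight
$i+l-1$. For $j\ge1$, the coefficient of $s^j$ in \eqref{formal} reads
\[
 (T(y)\nabla F_j)_v=\sum_{e\ni v}y^{e-v}w^eU_{j,e},
\]
where $U_{j,e}$ is a universal polynomial of total weight $j$ in the
derivatives $\partial_e^lF_i$ of positive weight with $i<j$. By
induction, this extends $\nabla F_j$ holomorphically, and hence $F_j$
too, since the domain is convex. Halving the radius for $\delta'$ at each
step and using Cauchy's estimates gives
$\norm{\nabla F_j}_\infty=O(R^{-j})$. This proves (b), and (c) follows
from (b) and the bound on $T^{-1}$.

If the inner sum in \eqref{formal} is stopped at $j=J$, the left side is
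holomorphic and bounded for $|s|$ up to a constant multiple of~$R$.
It agrees with 1 to order $s^J$, so Cauchy's estimate at $s=1$ gives~(a).

The first part of (d) follows from Euler's identity
$(1-j)F_j=\partial_dF_j$. For the second, evaluate $F_0$ and $F_1$ at
$d+N^{-2}\one$, where the eigenvalues of $\Omega$ are $N^{\pm O(1)}$, and
use $1\le\det\Lambda\le r^{N/2}$.
\end{proof}

Part (d) gives the bound on $F_j$ in Theorem~\ref{main}.

A \textit{base} of density $\lambda\in[1,N^{C_1}]$ is a nonnegative
vector $G\in\Lambda$ with $|G|\ge N/2$,
$\norm G_\infty\le2\lambda\log^2N$ and
$\norm{\Phi_i(G/\lambda)-\Phi_i(\one)}_2\le\beta/2$ for $i=1,2,3$.
For $\lambda\ge\lambda_0$, let $W_\lambda$ be the multiset containing
independent Poisson numbers of copies of the edges, each with mean
$(\lambda-\lambda_0)/D$. Put $G_\lambda=\lambda_0\one+W_\lambda$.

\begin{lemma}\label{typical}
\textup{(a)} W.o.p.\ $G_\lambda$ is a base with all entries at least
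$\lambda/\log^2N$, and every vector within distance $\log N$ of it is a
base.

\textup{(b)} Let $G$ be a base. Let $X_t$ be a random set of vertices of
$H(G)$ that starts empty or full and changes by gaining or losing whole
edges. Suppose that, given the past, each vertex of $X_t$ leaves at
rate $\alpha_t$ and each other vertex enters at rate
$(1+\negl)\alpha'_t$. Here $\alpha,\alpha'$ are deterministic and
$\int(\alpha_t+\alpha'_t)\,dt\le\log^3N$. Let $\eta_t$ solve
$\eta'=-\alpha\eta+\alpha'(1-\eta)$, starting from $0$ or $1$
respectively. Then w.o.p.
\begin{equation}\label{linear}
 \norm{A(X_t-\eta_tG)}_\infty\le\beta\lambda\quad\text{for all }t.
\end{equation}
If $\eta_T\ge N^{-c_1/2}$, then w.o.p.\ $X_T$ and all vectors within
bounded distance of it are $(\eta_T\lambda,\eta_T^{-1}\log^3N)$-typical.
The same holds for $G-X_T$, with $1-\eta_T$ in place of $\eta_T$. The
rates need only be as stated until \eqref{linear} first fails.
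\end{lemma}
\begin{proof}
For (a), use Poisson tail bounds and apply Lemma~\ref{freedman} to the
martingale $(G_s+(\lambda-s)\one)/\lambda$, $\lambda_0\le s\le\lambda$,
stopped if an entry exceeds $\log^2N$.

For (b), the process
$z_t=(X_t-\eta_tG)\exp(-\int_t^T(\alpha+\alpha'))$, stopped when
\eqref{linear} fails, is a martingale up to negligible drift. Apply
Lemma~\ref{freedman} to $z_t/\lambda$, for a sequence of times $T$
between which $\int(\alpha+\alpha')\le1$, to obtain~\eqref{linear}. Apply
it to $G/\lambda+z_t/(\eta_T\lambda)$ and
$G/\lambda-z_t/((1-\eta_T)\lambda)$ to obtain typicality. In all cases
the additional error is $O(\kappa^{1/3})=o(\beta)$, which leaves room for
the nearby vectors.
\end{proof}

\section{A random greedy matching}\label{S:greedy}

Fix a base $G$ of density $\lambda$ and put $m=|G|/r$. In this section,
edges and matchings are those of $H(G)$. Call a vertex set or a matching
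$X$ \textit{sparse} if $\norm{AX}_\infty\le\theta^{1/2}\lambda$. If $M$ is
a sparse matching, then $G-M\in\mathcal D(G)$, where we take
$L=\log^3N$. For such $M$ and $t\le\theta$, define
\[
 P_t(M)=t^{|M|}(1-t)^{m-|M|}\frac{\Zh(G-M)}{\Zh(G)},\qquad
 b_t(M,e)=\frac{\Zh(G-M-e)}{(1-t)\Zh(G-M)}.
\]
Here $|M|$ is the number of edges of $M$, and we set $b_t(M,e)=0$ if $e$
meets~$M$. By Lemma~\ref{ansatz}, the nonzero values of $b_t$ are
$(1+o(1))/\Delta_\lambda$, and their sum over the edges at an uncovered
vertex is $(1+\negl)/(1-t)$. Also
\begin{equation}\label{balance}
 P_t(M+e)=t\,b_t(M,e)P_t(M).
\end{equation}

The \textit{greedy process} starts with $M_0=\emptyset$ and adds each
edge $e$ at rate $b_t(M_t,e)$, for as long as $M_t$ is sparse. By
Lemma~\ref{typical}, w.o.p.\ it remains sparse with room to spare.
Multiplying the rates along a path shows that, up to negligible errors,
$M_t$ has distribution $P_t$ and its edges have independent uniform
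arrival times. Thus $P_t$ has total mass $1+\negl$, and we treat it as a
probability distribution. The \textit{$p$-thinning} of a matching keeps
each edge independently with probability~$p$. Up to negligible errors,
it takes $P_t$ to $P_{pt}$.

Since $b_t(M,f)b_t(M+f,e)$ is symmetric in $e$ and $f$, we have
\begin{equation}\label{mart}
 \partial_tb_t(M,e)+\sum_fb_t(M,f)\bigl(b_t(M+f,e)-b_t(M,e)\bigr)=\negl.
\end{equation}
So $b_t(M_t,e)$ is a martingale up to negligible drift.

Suppose that $G'$ is a base within distance $\log N$ of $G$, and that
$\sigma\le t\le\theta$. With probability $1-O(t\log N)$, the matching
$M_t$ avoids the copies missing from $G'$ and $G-M_t$ is typical. In that
case Lemma~\ref{ansatz}(b) shows that its probabilities under the two
bases agree within a factor $1+O(t\log N)$. Hence
\begin{equation}\label{tv}
 d_{\mathrm{TV}}(P_t^G,P_t^{G'})=O(t\log N).
\end{equation}

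For edges $e,f$ disjoint from $M$, put
$B(M;e,f)=|b_t(M+f,e)/b_t(M,e)-1|$. This is symmetric in $e$ and~$f$.

\begin{lemma}\label{influence}
If $M$ is sparse and $y$ is a fractional matching on the edges disjoint
from $M$, then $\sum_fy_fB(M;e,f)\le\ell$.
\end{lemma}
\begin{proof}
We may assume that $y$ is a matching. At most $r$ of its edges meet~$e$.
Split the others at random into $\lceil L^{r+2}\rceil$ classes. By the
Chernoff bound, we may assume that
$\norm{A\mathcal F}_\infty=o(\lambda L^{-r})$ for each
class~$\mathcal F$. By Lemma~\ref{ansatz}(b), the function
\[
 g(z)=\log\frac{\Delta_\lambda\Zh(G-M-e-\sum_{f\in\mathcal F}z_ff)}
               {\Zh(G-M-\sum_{f\in\mathcal F}z_ff)}
\]
is holomorphic and bounded for $\norm z_\infty\le2$. Average it over
multiplication of each variable by $l$-th roots of unity. The result is
a bounded function of the variables $z_f^l$, so its linear part is
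bounded too. This gives $\sum_f|[z_f^l]g|=O(2^{-l})$. Summing over
$l\ge1$ shows that each class contributes $O(1)$.
\end{proof}

Put $\varphi(x,y)=x\log(x/y)-x+y$. This function is nonnegative and
jointly convex. Part (b) of the next lemma is an analogue of Wu's
inequality for Poisson processes~\cite{Wu}. Our proof adapts the
stochastic approach to that inequality; see~\cite{ALS}.

\begin{lemma}\label{entropy}
Let $\eta\le\theta$ and let $\nu$ be a distribution on sparse matchings.
Let $\nu_t$ be its $(t/\eta)$-thinning, and put
$K(t)=\sum_M\nu_t(M)\log(\nu_t(M)/P_t(M))$. Then
\begin{itemize}\itemsep=0pt
\item[(a)] $K(t)\le O(t/\eta)K(\eta)+\negl$ for $t\le\eta/2$;
\item[(b)] $K(\eta)\le O(1)\sum_{M,e}
 \varphi\bigl(\nu(M+e),\,\eta\,b_\eta(M,e)\nu(M)\bigr)+\negl$.
\end{itemize}
Moreover, if $M$ has distribution $P_\eta$ and $|g|\le N^{O(1)}$, then
\begin{equation}\label{poincare}
 \Var g(M)\le O(1)\E\sum_{e\in M}\bigl(g(M)-g(M-e)\bigr)^2+\negl.
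\end{equation}
\end{lemma}
\begin{proof}
Sample from $\nu$ and give the edges independent uniform arrival times
in $[0,\eta]$. Let $M_t$ be the set of edges that have arrived by
time~$t$. This process adds $e$ at rate
$a_t(e)=\nu_t(M_t+e)/(t\nu_t(M_t))$. The rate is a martingale, since it
equals $(\eta-t)^{-1}$ times the conditional probability that $e$ is
still to arrive. Write $b_t(e)=b_t(M_t,e)$ and
$R(t)=\E\sum_e\varphi(a_t(e),b_t(e))$. From
$t\,\partial_t\nu_t(M)=|M|\nu_t(M)-\sum_e\nu_t(M+e)$ and \eqref{balance},
we obtain $K'(t)=R(t)+\negl$. Also $K(0)=0$.

Let $s<t$, and let $\E_s$ denote expectation given $M_s$. For $e$
disjoint from $M_s$, write $\E_sb_t(e)=(1+\delta_e)b_s(e)$, where
$|\delta_e|\le1$. We use the inequality
\[
 \varphi(x,y)=O\bigl(\varphi(x,(1+\delta)y)+y\delta^2\bigr)
 \qquad(|\delta|\le1).
\]
For $x\le16y$ it follows by comparing $\varphi(x,y)$ with
$(\sqrt x-\sqrt y)^2$, and for $x>16y$ by comparing it with
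$\varphi(x,2y)$. Together with Jensen's inequality, it gives
\[
 R(s)\le O(1)R(t)+O(1)\E\sum_eb_s(e)\delta_e^2 .
\]
By \eqref{mart},
\[
 |\delta_e|\le2\int_s^t\E_s\sum_fB(M_u;e,f)\,|a_u(f)-b_u(f)|\,du+\negl,
\]
where terms in which $e$ or $f$ meets $M_u$ are omitted. Let
$\chi(x)=\sqrt{1+x^2}-1$. This is convex,
$\delta_e^2=O(\chi(\delta_e))$, and $y\chi(x/y-1)=O(\varphi(x,y))$. By
Lemma~\ref{influence}, the weights $B(M_u;e,f)b_u(f)$ have sum at most
$\ell$, so Jensen's inequality gives
\[
 \delta_e^2\le\ell\int_s^t\E_s\sum_fB(M_u;e,f)\,
   \varphi(a_u(f),b_u(f))\,du+\negl.
\]
Multiply by $b_s(e)$, sum over $e$, and use Lemma~\ref{influence} again.
We find that
\[
 R(s)\le O(1)R(t)+\ell\int_0^tR(u)\,du+\negl.
\]
Integrating over $s\in[0,t]$ and using $\ell t=o(1)$ gives
$\int_0^tR\le O(t)R(t)+\negl$. Hence $R(s)\le O(1)R(t)+\negl$ for all
$s<t$. This implies (a), and letting $t\to\eta$ gives~(b).

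For \eqref{poincare}, rescale so that $\E g=0$ and $|g|\le\frac12$, and
apply (b) with $\nu$ proportional to $(1+g)P_\eta$. The terms in which
$M+e$ is not sparse are negligible.
\end{proof}

\section{Smoothness of the ratio}\label{S:smooth}

\subsection{First differences on average}

A \textit{star} at an edge $e$ of $H$ consists of pairwise disjoint edges
$f_u$, $u\in e$, with $u\in f_u$. Its \textit{rim} is the set
$C=\sum_uf_u-e$. Let $\mathcal C_e$ be the multiset of rims of the stars
at~$e$. By the codegree bound, every $(\mu,L)$-typical vector $d$
satisfies
\begin{equation}\label{rims}
 \sum_{C\in\mathcal C_e}d^C=(1+O(\beta))\Delta_\mu^r.
\end{equation}
Given $\lambda$ and $t$, put
$S_e(X)=\Delta_{t\lambda}^{-1}\sum_{C\in\mathcal C_e}X^CZ(X-C)$. The
\textit{test functions} are the following $N^{O(1)}$ functions with
values in $[0,1]$, defined where $Z(X)>0$:
\[
 g_e(X)=\Bigl(1-\frac{S_e(X)}{Z(X)}\Bigr)_+,\qquad
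 g_{e,C}(X)=\Bigl(1-\frac{Z(X+C)}{S_e(X+C)}\Bigr)_+
 \quad(C\in\mathcal C_e).
\]
Call a base \textit{good}, for $\lambda$ and $t$, if every test function
has mean at most $\sigma^{1/3}$ under~$P_t$.

\begin{lemma}\label{good}
For each $\lambda\in[\lambda_0,N^{C_1}]$ there is $t\in[\sigma,2\sigma]$
such that w.o.p.\ every vector within distance $\log N$ of $G_\lambda$ is
a good base.
\end{lemma}
\begin{proof}
Write $G=G_\lambda$, and ignore the negligible event excluded by
Lemma~\ref{typical}(a). Let $X_t$ be the vertex set of $M_t$, and put
$\gamma(t)=\E\log Z(X_t)$. Under $P_t$, the matching is uniform given its
vertex set, so $\gamma(t)=\Ent(M_t)-\Ent(X_t)$, where $\Ent$ is Shannon
entropy. Let $h_2$ be the binary entropy function. By subadditivity,
$\Ent(X_t)\le rm\,h_2(t)+\negl$. By Lemmas~\ref{ansatz}(b)
and~\ref{typical},
\[
 \Ent(M_t)=-\E\log P_t(M_t)
 =m\,h_2(t)+m\int_0^t\log\Delta_{(1-s)\lambda}\,ds+O(\eps m).
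\]
Therefore
\begin{equation}\label{lower}
 \gamma(t)\ge m\int_0^t\log\Delta_{s\lambda}\,ds-O(\eps m).
\end{equation}

Write $\Delta=\Delta_{t\lambda}$. For a sparse vertex set $X$ in
$\Lambda$, let $p(X)$ and $b_t(X,e)$ be given by the formulas for
$P_t(M)$ and $b_t(M,e)$, whether or not $Z(X)>0$. Consider two measures
on the pairs $(X,e)$ with $X+e$ sparse:
\[
 \mu_0=p(X)b_t(X,e)Z(X),\qquad\mu_1=p(X)b_t(X,e)Z(X+e)/\Delta.
\]
Let $t\ge t_0=N^{-c_1/2}$. The first measure has mass $m+\negl$. The
second has mass $(1+O(\beta))m$, by \eqref{balance} and because w.o.p.\
$X_t$ spans $(1+O(\beta))\Delta|X_t|/r$ edges. Also
\[
 \gamma'(t)=m\log\Delta-\sum\mu_0\log(\mu_0/\mu_1)+\negl.
\]
The last sum is at least $-O(\beta m)$, and
$\gamma(t_0)=O(t_0m\log N)$. By \eqref{lower}, the integral of the sum
over $[\sigma,2\sigma]$ is $O(t_0m\log N)$. Pinsker's inequality now gives
a value $t\in[\sigma,2\sigma]$ for which
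$\norm{\mu_0-\mu_1}_1/m$ has mean $O(N^{-c_1/6})$ over~$G$. Fix this~$t$.

Identify $H$ with its copy on the first copies of the vertices, and put
\[
 \mathrm{err}(e)=\sum_{X\cap e=\emptyset}p(X)\,|Z(X+e)/\Delta-Z(X)|.
\]
Copies of a vertex are interchangeable, so
$\norm{\mu_0-\mu_1}_1=(1+o(1))\Delta_\lambda^{-1}\sum_eG^e\,
\mathrm{err}(e)$. Here and below we omit sets within bounded distance of
a non-sparse set, since their contribution is negligible. By (H1), the
mean of $\mathrm{err}(e)$ over $G$ does not depend on~$e$, so it is at
most $\ell N^{-c_1/6}$.

Let $C$ be the rim of a star $(f_u)$ at~$e$, and suppose that
$X\supseteq C$ and $X\cap e=\emptyset$. We can pass from $X-C$ to $X$ by
adding the edges $f_u$ and then removing~$e$. By \eqref{balance}, adding
an edge multiplies $p$ by $(1+o(1))t^r/\Delta$. Hence the mean of
\[
 \sum_{X\supseteq C,\ X\cap e=\emptyset}
 p(X)\,|\Delta^{r-1}Z(X-C)-Z(X)|
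\]
is at most $\sigma^{-O(1)}N^{-c_1/6}$, where the exponent depends only
on~$r$. Sum over all rims and their $G^C$ copies, divide by $\Delta^r$,
and use~\eqref{rims}. This gives a bound of the same form for the mean
of $\sum_{X\cap e=\emptyset}p(X)|S_e(X)-Z(X)|$. Now
$Z(X)g_e(X)\le|S_e(X)-Z(X)|$ and
\[
 \Delta^{r-1}Z(X-C)g_{e,C}(X-C)
 \le|\Delta^{r-1}Z(X-C)-Z(X)|+|S_e(X)-Z(X)|.
\]
The set $X_t$ meets $e\cup C$ with probability $O(\sigma)$. By the choice
of $b$, it follows that each test function $g$ has mean $O(\sigma)$ when
we average over both $G$ and $X_t$.

It remains to show that $\bar g(W_\lambda)=\E(g(X_t)\mid W_\lambda)$ is
concentrated. Regard $W_\lambda$ as a matching of $H(G)$. For
$e\in W_\lambda$, we have $P_t^{G-e}(M)=P_t^G(M)q_e$, where
$q_e=b_t(M,e)/b_0(\emptyset,e)$. Thus
\[
 \bar g(W_\lambda-e)-\bar g(W_\lambda)=\Cov(g,q_e)+\negl.
\]
By \eqref{mart} and two applications of Lemma~\ref{influence},
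\[
 \sum_{e'\in W_\lambda}|\Cov(q_e,q_{e'})|
 \le O(1)\int_0^t\E\sum_fb_s(M_s,f)B(M_s;e,f)
      \sum_{e'\in W_\lambda}B(M_s;e',f)\,ds+\negl\le\ell\sigma.
\]
So the covariance matrix of the $q_e$ has norm at most $\ell\sigma$, and
$\sum_e\Cov(g,q_e)^2\le\ell\sigma$. A Poisson process satisfies
\eqref{poincare}; see~\cite{Wu}. Lemma~\ref{conc} therefore shows that
w.o.p.\ $\bar g\le O(\sigma)+\ell\theta^{-1}\sigma^{1/2}=o(\sigma^{1/3})$
for all test functions. The nearby bases are covered by~\eqref{tv}.
\end{proof}

For a test function $g$ and $p\le\frac12$, let $g^*(M)$ be the mean of
$g$ on the $p$-thinning of~$M$. Say that $M$ is \textit{$p$-smooth} if
$g^*(M)\le\sigma^{1/4}$ for every test function. The difference
$g^*(M)-g^*(M-e)$ is $(1-p)^{-1}$ times the covariance of $g$ with the
indicator that $e$ is kept. Bessel's inequality gives
\begin{equation}\label{bessel}
 \sum_{e\in M}\bigl(g^*(M)-g^*(M-e)\bigr)^2\le p.
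\end{equation}

\begin{cor}\label{smoothcor}
If $G$ is good and $\theta^2/3\le\eta\le\theta$, then a matching with
distribution $P_\eta$ is w.o.p.\ $(t/\eta)$-smooth.
\end{cor}
\begin{proof}
The mean of $g^*$ is at most $\sigma^{1/3}+\negl$. By \eqref{poincare},
\eqref{bessel} and Lemma~\ref{conc}, its deviation from the mean is
w.o.p.\ $O(\theta^{-2}\sigma^{1/2})=o(\sigma^{1/4})$.
\end{proof}

\subsection{Higher differences}

This subsection is deterministic. Fix $\lambda$ and
$t\in[\sigma,2\sigma]$, let $\theta^2\lambda/3\le\mu\le\lambda$, and put
$p=t\lambda/\mu$ and $\Delta=\Delta_\mu$. Fix $k\le J$. Let $d\in\Lambda$
be such that all vectors within a sufficiently large constant distance
of $d$, depending on $k$, are $(\mu,\theta^{-3})$-typical. Let
$h^\flat(y)\Zh(y)$ be the number of perfect matchings of $H(y)$ that are
not $p$-smooth. The symbols $U$ and $U^\flat$ denote the maxima of $h$
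and $h^\flat$ within a constant distance of~$d$. This distance depends
only on $k$, $r$ and $C_0$, and may increase from one statement to the
next. Put $\nabla_eh(y)=h(y+e)-h(y)$.

\begin{lemma}\label{high}
For all edges $e_1,\ldots,e_k$, we have
$\nabla_{e_1}\cdots\nabla_{e_k}h(d)=O(\sigma^{k/4}U+U^\flat)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{ansatz}(b) and Cauchy's estimates, the $j$-th differences
of $\Delta^{|z|/r}\Zh(d)/\Zh(d+z)$ in $z$ are $O(\eps^j)$. By Leibniz's
rule, it suffices to bound the differences of
$Z(d+z)/(\Delta^{|z|/r}\Zh(d))$. Those of order $k$ have the form
\[
 \frac{d!}{\Zh(d)}\,[x^d]\prod_{i=1}^k
   (\Delta^{-1}\partial^{e_i}-1)\,\ee^{\Psi},
 \qquad\text{where }\partial^e=\prod_{u\in e}\frac\partial{\partial x_u}.
\]

To expand a product of derivatives of $\ee^\Psi$, we partition the pairs
$(i,u)$ with $u\in e_i$ into groups, and choose for each group an edge
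containing its vertices. Call $i$ \textit{regular} if each of its pairs
is alone in its group and their edges form a star. Put
$R_e(x)=\Delta^{-1}\sum_{C\in\mathcal C_e}x^C$. Separating the regular
indices gives
\[
 \prod_{i=1}^k(\Delta^{-1}\partial^{e_i}-1)\,\ee^\Psi
 =\ee^\Psi\sum_{I\subseteq[k]}Y_I\prod_{i\notin I}(R_{e_i}-1),
\]
where $Y_I$ collects the terms on the index set $I$ with no regular
index. Its coefficients are nonnegative. Let $x_0=\Delta^{-1/r}d$. By
\eqref{rims}, $R_e(x_0)=O(1)$. In $Y_I(x_0)$, each group of size at
least two costs a factor $\kappa\theta^{-O(1)}$, and so does each
intersection that spoils a star. A group involves at most $r$ indices,
so $Y_I(x_0)=O(\eps^{|I|})$. For every monomial $x^C$ that contributes,
\[
 \frac{d!}{(d-C)!}\,\frac{\Zh(d-C)}{\Zh(d)}=O(x_0^C).
\]
So it is enough to prove, for $y$ near $d$ and $j\le k$, that
\begin{equation}\label{enough}
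 y!\,[x^y]\,\ee^\Psi\prod_{i=1}^j(R_{e_i}-1)
 =O(\sigma^{j/4}U+U^\flat)\,\Zh(y).
\end{equation}

Write the series as
$\ee^{(1-jp)\Psi}\prod_i(R_{e_i}-1)\ee^{p\Psi}$. The coefficients of $x^X$
in $\ee^{p\Psi}$ and $R_e\ee^{p\Psi}$ are $p^{|X|/r}Z(X)/X!$ and
$p^{|X|/r}S_e(X)/X!$. By the definition of the test functions,
\[
 \bigl|[x^X](R_e-1)\ee^{p\Psi}\bigr|
 =g_e(X)[x^X]\ee^{p\Psi}
 +\Delta^{-1}\sum_{C\in\mathcal C_e}g_{e,C}(X-C)[x^{X-C}]\ee^{p\Psi}.
\]
Substitute this for each factor. The left side of \eqref{enough},
divided by $\Zh(y)$, is then bounded in absolute value by a combination,
of total weight $O(1)$, of expressions
\[
 \frac1{\Zh(y')}\sum_M\E\prod_{i=1}^jg_i(X_i).
\]
Here $y'$ is $y$ minus at most $j$ rims, $M$ ranges over the perfect
matchings of $H(y')$, and the $g_i$ are test functions. The sets $X_i$
are formed by putting each edge of $M$ independently into at most one of
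them, with probability $p$ for each.

Suppose that $M$ is $p$-smooth. Given $X_1,\ldots,X_{i-1}$, the set $X_i$
is a thinning, with probability at most $2p$, of the remaining matching
$M_i$. The conditional mean of $g_i(X_i)$ is a function of $M_i$ with
mean at most $\sigma^{1/4}$, and \eqref{bessel} applies to it. Since
$M_i$ is itself a thinning of $M$, it satisfies \eqref{poincare} by the
Efron--Stein inequality. By Lemma~\ref{conc}, the conditional mean is at
most $2\sigma^{1/4}$ except with probability smaller than any power
of~$1/N$. Hence $\E\prod_ig_i(X_i)=O(\sigma^{j/4})$. The other matchings
contribute at most $U^\flat$, which proves~\eqref{enough}.
\end{proof}

\begin{lemma}\label{rigid}
For every edge $e$, we have
$\nabla_eh(d)=O(N^{C_0})\bigl(\sigma^{k/4}h(d)+U^\flat\bigr)$.
\end{lemma}
\begin{proof}
We first show that $U=O(h(d)+U^\flat)$. For $y$ near $d$, we have
\[
 Z(y+e)/\Delta\ge y!\,[x^y]R_e\ee^\Psi\ge\sum_M\bigl(1-g_e^*(M)\bigr),
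\]
where $M$ ranges over the perfect matchings of $H(y)$. Therefore
\begin{equation}\label{down}
 h(y)\le2h(y+e)+h^\flat(y).
\end{equation}
The proof of Lemma~\ref{high} for $\nabla_eh(y)$ uses $h$ only at vectors
obtained from $y+e$ by removing at most $r$ edges. By \eqref{down}, it
gives $\nabla_eh(y)=O(\sigma^{1/4}h(y+e)+U^\flat)$. So
$h(y+e)\le2h(y)+O(U^\flat)$, and the claim follows.

Put $\delta=\sigma^{k/4}h(d)+U^\flat$. All differences of $h$ of order at
least $k$ near $d$ are now $O(\delta)$. Let $D_e$ be the series
$\log(1+\nabla_e)$ with the terms of degree at least $k$ omitted, and put
\[
 \alpha_j=\max_{e_1,\ldots,e_j}|D_{e_1}\cdots D_{e_j}h(d)|
 \quad(1\le j<k),\qquad\alpha=\max_j\alpha_j.
\]
Let $y=d+\sum_{i\le j}n_ie_i$, with bounded nonnegative integers $n_i$.
If $f$ is an edge with $y-f\ge0$, then Newton's formula gives
\begin{equation}\label{newton}
 h(y-f)-h(y)=\exp\Bigl(\sum_in_iD_{e_i}\Bigr)
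   \bigl(\exp(-D_f)-1\bigr)h(d)+O(\delta),
\end{equation}
again with the terms of degree at least $k$ omitted.

Fix $e_2,\ldots,e_j$ and put $\omega_f=D_fD_{e_2}\cdots D_{e_j}h(d)$. The
positive and negative parts of a trade $z$ define the same translation.
Taking truncated logarithms of that translation shows that
$\omega\cdot z=O(\delta)$ if $z$ has size at most~$C_0$. By (H4), there is
$\xi\in\Sigma$ with $\omega_f=\xi\cdot f+O(N^{C_0}\delta)$ for all~$f$.

Fix a vertex $v$ and take $e_1\ni v$. Put
$q_f(y)=y^{f-v}\Zh(y-f)/\Zh(y)$. If $n_1\ge1$, then \eqref{rec} and
Lemma~\ref{ansatz}(a) give
\[
 \sum_{f\ni v}q_f(y)\bigl(h(y-f)-h(y)\bigr)=O(\delta),
\]
and $q_f(y)=0$ unless $y-f\ge0$. Also $\sum_f|q_f(y)|=O(1)$ for complex
$n_i$ of modulus up to a constant multiple of $1/\eps$. So the Taylor
coefficients of degree $l$ of the functions $q_f$ have absolute sum
$O(\eps^l)$.

Replace each $q_f$ by its Taylor polynomial of degree $k$, and substitute
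\eqref{newton}. We obtain a polynomial of degree at most $2k$ in
$n_1,\ldots,n_j$ that is $O(\delta)$ on $\{1,\ldots,2k+1\}^j$. All its
coefficients are therefore $O(\delta)$. The coefficient of
$n_2\cdots n_j$ gives
\[
 \sum_{f\ni v}q_f(d)\,\omega_f
 =O\Bigl(\sum_{i>j}\alpha_i+\eps\alpha+\delta\Bigr).
\]
This holds for every $v$, so Lemma~\ref{ansatz}(c) yields
$\alpha_j=O(\sum_{i>j}\alpha_i+\eps\alpha+N^{C_0}\delta)$. Downward
induction on $j$ gives $\alpha=O(\eps\alpha+N^{C_0}\delta)$, and so
$\alpha=O(N^{C_0}\delta)$. Finally, $\nabla_eh(d)=O(\alpha+\delta)$.
\end{proof}

\section{Proof of the main theorem}\label{S:proof}

Run $W_\lambda$ as a Poisson process for
$\lambda_0\le\lambda\le N^{C_1}$, and apply Lemma~\ref{good} on a grid of
$N^{O(1)}$ values of $\lambda$ with spacing at most $N^{-2}$. We can fix
an outcome in which
\begin{itemize}\itemsep=0pt
\item the conclusion of Lemma~\ref{good} holds at every grid point;
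\item at most $\frac14\log N$ edges arrive between consecutive grid
 points;
\item the final vector $G_{\mathrm{end}}$ has all entries
 $(1+o(1))N^{C_1}$.
\end{itemize}
Call a vector \textit{admissible} if it is within distance
$\frac12\log N$ of $G_\lambda$ for some grid point $\lambda$. It inherits
$\lambda$ and $t$ from that grid point. Any two admissible vectors are
joined by a path of $N^{O(1)}$ admissible vectors.

In this section we interpret $\log h(X)$ as zero if $X$ is not typical.
By Lemma~\ref{ansatz}(d), it is then bounded by $N^{O(1)}$ wherever
$Z(X)>0$.

\subsection{The vertex set of the greedy matching}

\begin{lemma}\label{planted}
Let $G$ be admissible and let $X$ be the vertex set of a matching with
distribution $P_\eta$, where $\eta=\theta^2/\ee$. Then
$\E\log h(X)=o(1)$.
\end{lemma}
\begin{proof}
Let $p=t/\eta$. As a vector, $X$ has distribution $\pi^G(X)h(X)$ on
typical sparse vectors, where
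\[
 \pi^G(X)=\eta^{|X|/r}(1-\eta)^{m-|X|/r}\,
   \frac{\Zh(X)\Zh(G-X)}{\Zh(G)}\prod_v\binom{G_v}{X_v}.
\]
We may restrict to those $X$ near which all vectors are typical and
sparse. Let $z$ be a signed sum of boundedly many edges, and let $z^+$ be
the sum of those with a plus sign. If $X+z\ge0$, then
$\pi^G(X)\le N^{O(1)}\pi^{G+z^+}(X+z)$. Corollary~\ref{smoothcor} for the
good base $G+z^+$ shows that $\sum_X\pi^G(X)h^\flat(X+z)$ is negligible.
There are $N^{O(1)}$ choices of~$z$. By Markov's inequality,
$U^\flat/h(X)$ is w.o.p.\ negligible.

Since $k$ is arbitrary, Lemma~\ref{rigid} shows that w.o.p.\
$h(X+e)=(1+\negl)h(X)$ for every~$e$. By \eqref{balance} and
\eqref{poincare}, $\Var\log h(X)$ is negligible. So w.o.p.\
$\log h(X)=c(G)+\negl$, where $c(G)=\E\log h(X)$.

By \eqref{tv}, the distributions of $X$ for the bases $G$ and $G+e$ are
at total variation distance $o(1)$. Hence $c(G+e)-c(G)$ is negligible,
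and so is $c(G)-c(G_{\mathrm{end}})$. For the base $G_{\mathrm{end}}$,
each vertex enters $X$ at a known rate, and Freedman's inequality shows
that w.o.p.\ all entries of $X$ are $(1+o(1))\eta N^{C_1}$.
Lemma~\ref{classical} gives $c(G_{\mathrm{end}})=o(1)$.
\end{proof}

\subsection{Arbitrary distributions on perfect matchings}

Fix an admissible $G$ and any distribution $\nu$ on the perfect matchings
of $H(G)$. Thinning is a process of the kind covered by
Lemma~\ref{typical}(b), so the $\theta$-thinning of $\nu$ is w.o.p.\
sparse. Condition on this event, which changes every quantity below by a
negligible amount, and define $K(\cdot)$ as in Lemma~\ref{entropy} with
$\eta=\theta$. The next argument is in the spirit of Gross's derivation
of hypercontractivity~\cite{Gross}.

\begin{lemma}\label{transfer}
If $X$ is the vertex set of the $\theta^2$-thinning of $\nu$, then
$\E\log h(X)\le\ell K(\theta^2)+o(1)$.
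\end{lemma}
\begin{proof}
Put $\tau=\log^2N$ and $\eta_s=\theta^2\ee^{-s}$. Starting from $X$, run
the following Markov chain for $0\le s\le1$. Each edge $e\subseteq X$ is
removed at rate $(1+\tau)Z(X-e)/Z(X)$. Each edge $e$ disjoint from $X$ is
added at rate $\tau\eta_sb_{\eta_s}(X,e)$, provided that $X+e$ is sparse.
By \eqref{rec}, every vertex of $X$ leaves at rate exactly $1+\tau$.
Apply Lemma~\ref{typical}(b) to the thinning followed by this chain. At
each time, the state and its neighbours are w.o.p.\ sparse and
$(\eta_s\lambda,\theta^{-3})$-typical.

Regard $P_{\eta_s}$ as a distribution on vertex sets. Let $u$ be the
density of the state with respect to it, and let $\mathcal K(s)$ be the
relative entropy. Thus $\mathcal K(0)\le K(\theta^2)$. For each pair of
states $X,X+e$, write $u_0=u(X)$, $u_1=u(X+e)$ and
\[
 w=P_{\eta_s}(X)\,\eta_sb_{\eta_s}(X,e)=P_{\eta_s}(X+e)\,Z(X)/Z(X+e).
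\]
Put $\mathcal I=\sum w\,(u_1-u_0)\log(u_1/u_0)$. Differentiation gives
\[
 \mathcal K'(s)=-\tau\mathcal I-\sum w\,\varphi(u_1,u_0)+\negl
 \le-\tau\mathcal I+\negl.
\]
Apply Lemma~\ref{entropy}(b) to a uniform perfect matching of the state.
Since $\varphi(u_1,u_0)\le(u_1-u_0)\log(u_1/u_0)$, it gives
$\mathcal K\le O(\mathcal I)+\negl$. Consequently $\mathcal K(1)$ is
negligible and $\int_0^1\mathcal I\,ds\le K(\theta^2)+\negl$. By
Pinsker's inequality and Lemma~\ref{planted}, $\E\log h=o(1)$ at time~1.

We now follow $\E\log h$ along the chain. Write $q=h(X+e)/h(X)$ and
restrict the sums to typical pairs. For a fixed upper state $X'=X+e$,
\[
 w\,(q-1)=P_{\eta_s}(X')\Bigl(\frac{\Zh(X'-e)}{\Zh(X')}
   -\frac{Z(X'-e)}{Z(X')}\Bigr).
\]
So \eqref{rec} and Lemma~\ref{ansatz}(a) give
$\sum wu_1(q-1)\le\negl$. Therefore
\begin{align*}
 \frac d{ds}\E\log h
 &=\sum w\,\bigl(\tau u_0-(1+\tau)u_1\bigr)\log q+\negl\\
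 &\ge\sum w\,\bigl(u_1(q-1-\log q)-\tau(u_1-u_0)\log q\bigr)-\negl.
\end{align*}
If $q\ge\tau^2$, the last summand is nonnegative. Otherwise
$|\log q|=O(\log N)$, because $Z(X+e)\ge Z(X)$, and so
$q-1-\log q\ge(\log q)^2/\ell$. With $y=|\sqrt{u_1}-\sqrt{u_0}|$, we have
$|u_1-u_0|\le2y\sqrt{u_1}+y^2$. Completing the square shows that the
summand is at least $-\ell wy^2$. Since
$y^2\le(u_1-u_0)\log(u_1/u_0)$, the derivative is at least
$-\ell\mathcal I-\negl$. Integration completes the proof.
\end{proof}

\begin{lemma}\label{upper}
We have $\Ent(\nu)+\frac12K(\theta)\le\log\Zh(G)+o(1)$. Consequently
$h(G)\le2$, and $h^\flat(G)$ is negligible when $p=t$.
\end{lemma}
\begin{proof}
List the edges of a sample from $\nu$ in uniformly random order
$e_1,\ldots,e_m$, and put $Y_j=G-e_1-\cdots-e_j$. Independently choose
$j_1\le j_2$ so that $j_1$ and $m-j_2$ are binomial with parameters
$(m,\theta)$ and $(m,\theta^2)$. We bound the entropy
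$\Ent(\nu)+\log m!$ of the list in three parts, conditioning on
$j_1,j_2$ throughout.

By the definition of $P_\theta$, the first $j_1$ edges have entropy
\[
 \E\log\frac{m!\,\Zh(G)}{(m-j_1)!\,\Zh(Y_{j_1})}-K(\theta)+\negl.
\]
Each $Y_j$ is a thinning conditioned on an event of probability at least
$1/(m+1)$, so w.o.p.\ all the $Y_j$ with $j\le j_2$ are typical. In that
case the numbers $\Zh(Y_j-e)/((m-j)\Zh(Y_j))$, for $e\subseteq Y_j$, have
sum $1+\negl$. Gibbs' inequality bounds the conditional entropy of the
next $j_2-j_1$ edges by
\[
 \E\log\frac{(m-j_1)!\,\Zh(Y_{j_1})}{(m-j_2)!\,\Zh(Y_{j_2})}+\negl.
\]
The remaining edges have conditional entropy at most
$\E\log((m-j_2)!\,Z(Y_{j_2}))$. Adding the three bounds gives
\[
 \Ent(\nu)\le\log\Zh(G)-K(\theta)+\E\log h(Y_{j_2})+\negl.
\]
The set $Y_{j_2}$ is a $\theta^2$-thinning. By Lemmas~\ref{transfer}
and~\ref{entropy}(a),
$\E\log h(Y_{j_2})\le\ell\theta K(\theta)+o(1)$. This proves the first
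claim.

If $H(G)$ has a perfect matching, taking $\nu$ uniform gives
$h(G)\le1+o(1)$. Next let $g$ be a test function, and take $\nu$ uniform
on the perfect matchings with $g^*(M)>\sigma^{1/4}$, if there are any.
Since $G$ is good, Pinsker's inequality gives $K(t)\ge\sigma^{1/2}$. By
Lemma~\ref{entropy}(a), $K(\theta)$ is at least a constant times
$\theta\sigma^{-1/2}=\theta^{-4}$. So there are at most
$\ee^{-1/\theta}\Zh(G)$ such matchings. Summing over $g$ completes the
proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The chosen Poisson process leads from $\lambda_0\one$ to
$G_{\mathrm{end}}$ in $N^{O(1)}$ steps, each of which adds one edge. All
vectors within bounded distance of this path are admissible. Apply
Lemma~\ref{rigid} with $\mu=\lambda$ and $k$ arbitrarily large. By
Lemma~\ref{upper}, each step changes $h$ by a negligible amount. By
Lemma~\ref{classical}, $h(G_{\mathrm{end}})=1+O(N^{-a_0})$. Hence
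$h(\lambda_0\one)=1+O(N^{-a_0})$ for sufficiently large~$J$, as required.
\end{proof}

\section{Designs, arrays and hypercubes}\label{S:examples}

We now verify the hypotheses for one large family of hypergraphs. Let
$\mathcal L$ be a product of a fixed number of lattices. Each factor is
either the lattice of subsets of an $n_i$-set or the lattice of
subspaces of $\mathbb F_q^{n_i}$, with $q$ fixed. Ranks in $\mathcal L$
are vectors.

Fix a rank $k$ and an antichain $\mathcal T$ of ranks $t<k$, such that
every coordinate is positive in some $t\in\mathcal T$. The vertices of
$H$ are the elements whose rank is in $\mathcal T$. The edges are the
elements of rank $k$, each containing the vertices below it. Let $s_i$ be
the number of atoms in the $i$-th factor.

\begin{thm}\label{geometry}
If $H$ is regular and $\min_is_i\ge N^{c'}$ for a fixed $c'>0$, then
Theorem~\ref{main} applies to~$H$.
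\end{thm}
\begin{proof}
Condition (H1) is clear. The number of elements of rank $j'$ above a
given element of rank $j\le j'$ is $\Theta(s^{j'-j})$.

For (H2), suppose that an edge above $v$ shares distinct vertices $u,u'$
with an edge of~$M$. Put $g=u\vee u'$. There are $O(1)$ choices for
$\rk u$, $\rk g$ and $R=g\wedge v$. Every edge above $R$ contains a vertex
above $R$ of the same rank as $v$. So $M$ has $O(s^{\rk v-\rk R})$ edges
above $R$, and each gives $O(1)$ choices of~$g$. There are
$O(s^{k-\rk v-\rk g+\rk R})$ edges above $g\vee v$. The total is
$O(s^{k-\rk g})=O(D/\min_is_i)$, since $g>u$.

For the remaining conditions we use standard facts about the Johnson and
Grassmann schemes~\cite{Delsarte,FW}. For one factor, the functions on
elements of rank $k$ decompose into inequivalent absolutely irreducible
modules $U_0,\ldots,U_k$. Let $B_t$ be the inclusion matrix between
ranks $t$ and~$k$. Then $B_t^{\mathrm T}B_t$ vanishes on $U_j$ for $j>t$.
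For $j\le t$, its eigenvalue on $U_j$, divided by the degree, is
\begin{equation}\label{eigen}
 \gamma_j=\binom{k-j}{t-j}_{\!q}\,q^{j(k-t)}
 \binom{n-t-j}{k-t}_{\!q}\Big/\binom{n-t}{k-t}_{\!q}\ge1-o(1),
\end{equation}
where $q=1$ for sets. Take tensor products and sum over
$t\in\mathcal T$. It follows that $Q$ has $O(1)$ distinct eigenvalues,
all in $\{0\}\cup[\frac12,r]$. So $Q^+$ is a polynomial in $Q$ with
bounded degree and coefficients, which gives~(H3).

The real span of the trades is the sum of the modules
$U_j=\bigotimes_iU_{j_i}$ for which $j$ is not below any
$t\in\mathcal T$. Fix such a~$j$. Within an element of rank $2k_i$ of the
$i$-th factor, the inclusion matrices have full row rank~\cite{Kantor}.
So there is an integer vector supported there that is killed by
$B_{j_i-1}$ (a vacuous condition if $j_i=0$) but not by $B_{j_i}$. The
tensor product $z$ of these vectors is a trade of bounded size. Its
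component $z_j$ in $U_j$ has norm at least $N^{-O(1)}$, since
$B_jz_j=B_jz$ is a nonzero integer vector. By Schur's lemma, the mean of
$(\omega\cdot z')^2$ over the translates $z'$ of $z$ is at least
$\norm{\omega_j}_2^2\norm{z_j}_2^2/\dim U_j$. This bounds the component
of $\omega$ in the span of the trades. The orthogonal component has the
form $e\mapsto\xi\cdot e$, so (H4) holds.
\end{proof}

Theorem~\ref{geometry} gives the asymptotic number of each of the
following, with labelled classes, whenever $\one\in\Lambda$. That
condition holds in particular whenever at least one such object exists.
\begin{itemize}\itemsep=0pt
\item Steiner systems and their $q$-analogues. Use one factor.
\item Large sets of these systems. Add a factor whose atoms are the
 classes, and use edges of rank $(k,1)$ and vertices of ranks $(k,0)$
 and $(t,1)$.
\item Resolved systems. Use edges of rank $(k,1)$ and vertices of ranks
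 $(t,0)$ and $(1,1)$, where $2\le t\le k$. The case $t=k$ gives
 1-factorisations of complete hypergraphs and parallelisms of projective
 spaces.
\item Orthogonal arrays of index one. Use $k$ factors, with edges of rank
 $(1,\ldots,1)$ and vertices of all 0-1 ranks of weight~$t$.
\end{itemize}
In the second and third cases, the number of classes is the one that
makes $H$ regular. We write out two of the formulas.

\begin{cor}\label{OA}
Fix $k>t\ge1$. Put $r=\binom kt$ and $\rho=\sum_{j\le t}\binom kj(n-1)^j$.
The number of subsets of $[n]^k$ in which every $t$ coordinates take
every value exactly once is
\[
 \Bigl(\frac{n^{k-t}}{\ee^{r-1}}\Bigr)^{n^t}(2\pi)^{(rn^t-\rho)/2}\,
 n^{(k-t)(\rho-r(n-1)^t)/2}\exp\bigl(\mathcal P(n)+O(1/n)\bigr),
\]
where $\mathcal P$ is a computable rational polynomial of degree less
than~$t$.
\end{cor}
The case $k=t+1$ counts Latin hypercubes, and the case $t=2$ counts
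$(k-2)$-tuples of mutually orthogonal Latin squares.
\begin{proof}
In $\mathbb Z^n$, write $\one=nu+y$, where $u$ is a coordinate vector and
$y$ has sum zero. Expand $\one^{\otimes k}$. The terms with more than $t$
factors $y$ are trades, and the others are divisible by $D=n^{k-t}$.
Hence $\one\in\Lambda$.

The ratio $\det\Lambda/\sqrt{\det(Q|_\Sigma)}$ equals $D^{\rho/2}$
divided by the covolume of the lattice of trades. That is also the
covolume of the lattice of integer vectors orthogonal to the trades. The
latter has a basis consisting of the $\rho$ products of indicators
$1[x_i=a]$, $a\ne n$, over at most $t$ distinct coordinates. Subtracting
$1/n$ from each indicator is a unitriangular change of basis, after which
different sets of coordinates are orthogonal. For one coordinate, the
$n-1$ centred indicators have Gram determinant $1/n$. So the full Gram
determinant is $n$ to the power
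\[
 \sum_{j\le t}\binom kj\bigl((k-j)(n-1)^j-j(n-1)^{j-1}\bigr)
 =r(k-t)(n-1)^t,
\]
in agreement with~\cite{KLP}. This evaluates $F_0+F_1$.

By \eqref{cumulants} and Isserlis' theorem, the cumulant part of
$F_j(\one)$ for $j\ge2$ is a sum, over tuples of boundedly many edges, of
products of the numbers $1/D$ and $\Cov(Y\cdot e,Y\cdot f)$ with rational
coefficients. On each orbit of tuples, these numbers and the size of the
orbit are rational functions of~$n$. So $F_j(\one)$ is a rational
function of~$n$, and it is $o(n^t)$ by Theorem~\ref{main}. Let
$\mathcal P$ be the polynomial part of $F_2+\cdots+F_J$ for large~$J$.
\end{proof}

\begin{cor}\label{qSteiner}
Fix a prime power $q$ and $k>t\ge1$. Put $N=\binom nt_q$,
$r=\binom kt_q$ and $D=\binom{n-t}{k-t}_q$. If $\one\in\Lambda$, the
number of families of $k$-subspaces of $\mathbb F_q^n$ that cover every
$t$-subspace exactly once is
\[
 [\mathbb Z^V:\Lambda]\,\Bigl(\frac D{\ee^{r-1}}\Bigr)^{N/r}
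 \prod_{j=0}^t\gamma_j^{-\frac12\left(\binom nj_q-\binom n{j-1}_q\right)}
 \exp\bigl(\mathcal P(q^n)+O(q^{-n})\bigr),
\]
where $\gamma_j$ is given by \eqref{eigen} and $\mathcal P$ is a
computable rational polynomial of degree less than~$t$.
\end{cor}
\begin{proof}
Here $Q$ is nonsingular, and its eigenvalues are the $\gamma_j$ with
multiplicities $\binom nj_q-\binom n{j-1}_q$. The last paragraph of the
previous proof applies with $q^n$ in place of~$n$.
\end{proof}

By~\cite{KSS}, for large $n$ the condition $\one\in\Lambda$ in
Corollary~\ref{qSteiner} is equivalent to the divisibility of
$\binom{n-j}{t-j}_q$ by $\binom{k-j}{t-j}_q$ for $0\le j<t$.

\section{Appendix}

This section contains the three lemmas whose proofs were postponed.

\begin{lemma}\label{freedman}
Let $\log N\le L\le N^{c_1}$ and $\lambda\ge1$. Let $z_t\in\mathbb R^V$
be a compensated jump martingale with $\norm{z_t}_\infty=O(L)$, whose
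jumps have the form $\alpha e$ with $e\in E$ and $\alpha=O(L/\lambda)$.
Suppose that the jumps involving any one vertex have total rate at most
$\lambda a_t$, where $a_t$ is deterministic and $\int a_t\,dt=O(L^2)$.
Then w.o.p., at all times, each of $\Phi_1(z_t)$, $\Phi_2(z_t)$,
$\Phi_3(z_t)$ and $\diag(Az_t)$ is within $O(\kappa^{1/3})$ of its
initial value in the $2$-norm.
\end{lemma}
\begin{proof}
Let $\Phi$ be one of the four matrices. By the codegree bound, the change
in $\Phi$ caused by a jump is a symmetric matrix with absolute row sums
at most $\kappa L^{O(1)}$. Weight the entrywise absolute values of these
matrices by the jump rates, sum them, and integrate over time. The result
has row sums at most $L^{O(1)}$. So the martingale part of $\Phi(z_t)$
has jumps and predictable quadratic variation of norm at most
$\kappa L^{O(1)}$.

The matrix Freedman inequality~\cite{Tropp} states that a symmetric
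$N\times N$ martingale, with jumps and predictable quadratic variation
bounded in norm by $R$, ever moves by $x$ with probability at most
$2N\exp(-x^2/(2R+2Rx/3))$. We apply it, after discretising time, with
$x=\kappa^{1/3}$.

Only $\Phi_1$ and $\Phi_2$ have a drift. In row $v$, the nonlinear part
of a jump in direction $f$ has absolute sum at most
$L^{O(1)}\lambda^{-2}D^{-1}$ times the number of edges $e\ni v$ with
$|e\cap f|\ge2$. The jump rates divided by $\lambda a_t$ form a
fractional matching. So (H2) bounds the total drift by $\kappa L^{O(1)}$.
\end{proof}

The next lemma is a standard consequence of a Poincar\'e inequality;
compare~\cite{AS}.

\begin{lemma}\label{conc}
Suppose that a random multiset $M$ satisfies \eqref{poincare} for all
bounded functions. Let $0\le g\le1$ and $\delta\ge1/N$. If w.o.p.\
$\sum_{e\in M}(g(M)-g(M-e))^2\le\delta$, then w.o.p.\
$|g-\E g|\le\theta^{-1}\delta^{1/2}$.
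\end{lemma}
\begin{proof}
Subtract the mean from $g$ and apply \eqref{poincare} to $g^j$. This
gives
\[
 \E g^{2j}\le(\E g^j)^2+O(\delta)\E(|g|+\delta^{1/2})^{2j-2}+\negl.
\]
By H\"older's inequality and induction over $j=1,2,4,\ldots$, we have
$\E g^{2j}=O(\delta^j)$. Now apply Markov's inequality with $j$ large.
\end{proof}

Finally we treat very large multiplicities. The use of short trades to
locate the main contribution to the integral follows~\cite{KLP}.

\begin{lemma}\label{classical}
Let $\mu\ge N^{10r+10}$, and let $d\in\Lambda$ be $(\mu,L)$-typical with
all entries $(1+o(1))\mu$. Then $h(d)=1+O(N\mu^{-1/5})$.
\end{lemma}
\begin{proof}
By the proof of Lemma~\ref{ansatz}, $m_e=(1+o(1))\mu/D$. Let the $n_e$ be
independent Poisson variables with means $m_e$. Stirling's formula gives
\[
 Z(d)=(1+O(N/\mu))\,\ee^{F_0(d)}\prod_v(2\pi d_v)^{1/2}\,
 \operatorname{Prob}\Bigl(\sum_en_ee=d\Bigr).
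\]
With $\Lambda^*$ the dual lattice in $\Sigma$, the probability equals
\[
 \frac{\det\Lambda}{(2\pi)^\rho}\int_{\Sigma/2\pi\Lambda^*}
 \exp\Bigl(\sum_em_e(\ee^{iy\cdot e}-1)-iy\cdot d\Bigr)\,dy.
\]
If some $y\cdot e$ is further than $\mu^{-2/5}$ from $2\pi\mathbb Z$, the
integrand has modulus at most $\exp(-\mu^{1/5}/(3D))$. This is much
smaller than the gaussian value
$\det\Lambda/\sqrt{\det(2\pi\Omega)}\ge(4\pi r\mu)^{-N/2}$.

Otherwise, let $\omega_e$ be the small residue of $y\cdot e$
modulo~$2\pi$. For a trade $z$ of size at most $C_0$, the number
$\omega\cdot z$ is small and lies in $2\pi\mathbb Z$, so it is zero. By
(H4), $\omega_e=\xi\cdot e$ for some $\xi\in\Sigma$, and then
$y-\xi\in2\pi\Lambda^*$. The remaining domain is therefore
$\{y\in\Sigma:\max_e|y\cdot e|\le\mu^{-2/5}\}$.

On this domain $f(y)=O(N\mu^{-1/5})$. Since $\Var(Y\cdot e)\le1/m_e$, the
gaussian vector $Y$ lies outside it with probability at most
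$2|E|\exp(-\mu^{1/5}/(3D))$. Hence
$Z(d)=(1+O(N\mu^{-1/5}))\ee^{F_0(d)+F_1(d)}$. The remaining terms of
$\log\Zh(d)$ are $O(N/\mu)$, by Lemma~\ref{ansatz}(d).
\end{proof}

\end{document}
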